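# Polar spaces of large rank have no ovoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $d_0$ such that no finite classical polar space of rank at least $d_0$ has an ovoid. More strongly, a disjoint union of point-pencils in a polar space of rank $d$ contains at most a fraction $C\exp(-c\sqrt d)$ of the generators, with constants independent of the field. For hyperbolic quadrics and Hermitian varieties, earlier results required the rank to grow with the characteristic. The main new tool is a Freiman-type theorem for sets that are nearly invariant under many scalars.

## 1. Introduction

Let $\mathcal P$ be a finite classical polar space of rank $d$ and parameter $e$ over $\mathbb F_q$, where $q=p^h$. We follow the notation of De Boeck, D'haeseleer and Rodgers [8], and put
$$\theta=q^{d+e-1}.$$
A *partial ovoid* is a set of pairwise non-collinear points. It has at most $\theta+1$ points. Equality holds exactly when it is an *ovoid*, that is, when it meets every generator.

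The point-pencils at the points of a partial ovoid are disjoint, and their union is the basic example of a Cameron–Liebler set of generators. Ovoids are also the case $m=a=1$ of the $(m,a)$-ovoids introduced in [8]. Deciding which polar spaces have ovoids has been a central problem of finite geometry since the work of Thas [18].

**Previous results.** There are no ovoids in $\mathcal Q^-(2d+1,q)$ or $\mathcal H(2d,q)$ for $d\ge2$, nor in $\mathcal W(2d-1,q)$ for $d\ge3$ [18]. There are none in $\mathcal Q(2d,q)$ for $d\ge4$ [11, 18]. This leaves $\mathcal Q^+(2d-1,q)$ and $\mathcal H(2d-1,q)$. Both families have ovoids in small rank, for instance $\mathcal Q^+(7,p)$ for every prime $p$ [7].

The main general obstruction is due to Blokhuis and Moorhouse [4]. A partial ovoid $\mathcal O$ of a polar space in $\mathbb F_q^n$ satisfies
$$|\mathcal O|\le\binom{p+n-2}{p-1}^h+1. \tag{1}$$
This excludes ovoids only when $d$ is at least of order $\sqrt p$. Its refinements [2, 14] and the combinatorial bounds of [3, 13] also need $d$ to grow with the field. To my knowledge, for no fixed rank was either family known to be free of ovoids for all $q$.

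**Theorem 1.** *There are absolute constants $C,c>0$ such that every partial ovoid $\mathcal O$ of every finite classical polar space of rank $d$ satisfies*
$$|\mathcal O|\le C\exp(-c\sqrt d)\,q^{d+e-1}.$$
*In particular, there is an absolute constant $d_0$ such that no finite classical polar space of rank $d\ge d_0$ has an ovoid.*

The exponent of $q$ cannot be lowered. To see this, let $p\equiv1\pmod 4$ and $n=2d-2$, and consider the hyperbolic form $x_0x_{n+1}+x_1^2+\dots+x_n^2$. The points $(1,x,-x\cdot x)$ with $x\in\mathbb Z^n\cap[0,\sqrt{p/n})^n$ form a partial ovoid of size at least $n^{-n/2}p^{d-1}$.

I have not computed $d_0$, and the theorem does not decide small cases such as $\mathcal Q^+(9,q)$. We fix $d_0$ so that $C\exp(-c\sqrt{d_0})<1/2$.

**Corollary 2.** *Let $d>d_0$.*

1. *Every non-empty $m$-ovoid of a polar space of rank $d$ has $m>d-d_0$.*
2. *In $\mathcal Q^+(2d-1,q)$ and $\mathcal H(2d-1,q)$, the parameter $x$ of a Cameron–Liebler set that is trivial in the sense of [8] satisfies $\min(x,\theta+1-x)\le C\exp(-c\sqrt d)\,\theta$.*

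By contrast, $\mathcal Q^+(5,q)$ has trivial Cameron–Liebler sets of every parameter [8, §3].

Theorem 1 rests on the following result, whose constants do not depend on the characteristic. Here $tA=\{ta:a\in A\}$.

**Theorem 3.** *There are absolute constants $C_0,N_0\geq 1$ with the following property. Let $A=-A$ be a non-empty subset of a finite $\mathbb F_q$-vector space. Let $M\ge1$, and let $R\subseteq\mathbb F_q^*$ have size $N\ge N_0$. Suppose that*
$$|A+tA|\le N^M|A|\qquad\text{for all }t\in R.$$
*Then there are a subfield $F$ with $|F|\ge\sqrt N$, an $F$-subspace $T$ and a vector $a$ such that*
$$|A\cap(a+T)|\ge|F|^{-C_0M^2}|A|,\qquad |T|\le|F|^{C_0M^2}\,C_0^{\dim_FT}\,|A|.$$

**Outline.** Section 3 proves Theorem 3. Section 4 shows that most points of a large partial ovoid have representing vectors in a translate of an approximate group of size about $q^d$. If few scalars nearly preserve this approximate group, the losses in this statement can be reduced. Iterating, we reach the situation of Theorem 3 (Section 6). A large part of the partial ovoid then lies in a small subspace over a subfield, and Section 5 shows that this is impossible.

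Several ideas are borrowed. The minimisation in Section 3 combines ideas of Petridis [15] and of Gowers, Green, Manners and Tao [9]. Lemma 4 uses a sum-product dichotomy in the style of [5]. Section 5 uses the rank argument behind (1), and tangent spaces of determinantal varieties as in [1].

## 2. Quoted tools

Logarithms are natural and all implied constants are absolute. We write $A^{(j)}$ for the $j$-fold sumset, $U_A$ for a uniform random element of $A$, and $\|\mu\|^2=\sum_x\mu(x)^2$. A *$K$-approximate group* is a finite symmetric set $P\ni0$ such that $K$ translates of $P$ cover $P+P$.

**(T1) Sumsets** [17, Chapters 2 and 6]. A set $X$ is covered by at most $|X+Y|/|Y|$ translates of $Y-Y$. If $|Y-Y|\le K|Y|$, then $Y-Y$ is a $K^{O(1)}$-approximate group. For symmetric $A$ and non-zero scalars $t,t'$, Ruzsa's triangle inequality gives
$$|tA+t'A|\cdot|tA\cap(z+t'A)|\le|A+A|^2. \tag{2}$$

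**(T2) Weighted Balog–Szemerédi–Gowers theorem** [16, Lemma 1.4.1]. Let $K\ge2$, and let $\mu$ be a symmetric probability measure on a finite group with $\|\mu*\mu\|\ge\|\mu\|/K$. Then there is a $K^{O(1)}$-approximate group $P$ with $|P|\le K^{O(1)}\|\mu\|^{-2}$, some translate of which has measure at least $K^{-O(1)}$.

**(T3) Entropy** [10, §1.1, Propositions 1.2 and 1.4]. Put $\rho(X,Y)=H(X-Y)-\frac12H(X)-\frac12H(Y)$, computed with independent copies. This quantity is symmetric, satisfies the triangle inequality, and is at least $\frac12|H(X)-H(Y)|$. For a homomorphism $\pi$, the *fibring inequality* says that $\rho(X,Y)$ is at least $\rho(\pi X,\pi Y)$ plus the average of $\rho\big((X\mid\pi X=x),(Y\mid\pi Y=y)\big)$.

For every $Y$ there is a set $S$ with $\rho(U_S,Y)\le6\rho(Y,Y)+\log2$ and $|S-S|\le4\exp(12\rho(Y,Y))|S|$. Taking $P=S-S$ gives a $K$-approximate group with
$$\log K+\rho(U_P,Y)=O(\rho(Y,Y)+1). \tag{3}$$

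**(T4) Algebraic sets.** The degree of an affine algebraic set means the sum of the degrees of all its irreducible components over the algebraic closure. Bézout's inequality gives the following [12, Proposition 2.3].

- The zero set of $j$ quadrics has degree at most $2^j$.
- The zero set of any family of polynomials of degree at most $D$ in $n$ variables has degree at most $D^n$.
- A set of degree $\Delta$ and dimension at most $m$ has at most $\Delta|F|^m$ points over a finite field $F$.

If a set has degree $\Delta$ and all its components have dimension $m$, then the polynomials of degree at most $D$ restrict to a space of functions on it of dimension at most $\Delta\binom{D+m}{m}$ (Chardin [6]).

## 3. Proof of Theorem 3

### 3.1. A sum-product lemma

**Lemma 4.** *Let $K\ge2$ be an integer, $P$ a $K$-approximate group in a finite field $F$, and $R\subseteq F^*$ a set with $|R|\ge K^{20}$. Suppose that $K$ translates of $P$ cover $tP$, for each $t\in R$. Then there is an additive subgroup $G$ with $tG=G$ for all $t\in R$ and $\rho(U_P,U_G)=O(\log K)$.*

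*Proof.* Let $\kappa(E)$ be the least number of translates of $P$ that cover $E$. Then
$$\kappa(E+E')\le K\kappa(E)\kappa(E'),\qquad \kappa(tE)\le K\kappa(E)\quad(t\in R).$$
For non-zero $u\in R-R$ we get $\kappa(uP)\le K^3$, so $|P+u^{-1}P|=|uP+P|\le K^4|P|$. By (T1), $\kappa(u^{-1}P)\le K^5$, and hence $\kappa(u^{-1}P^{(2)})\le K^6$.

Put $G=\{\xi\in F:\kappa(\xi R)\le K^8\}$. We claim:

$(*)$ *If a translate of $P$ contains $r_i\xi$ for distinct $r_0,\dots,r_K\in R$, then $\xi\in G$.*

Indeed, for each $t\in R$, two of the elements $tr_i\xi$ lie in one translate of $P$. Thus $t\xi\in(r_i-r_j)^{-1}P^{(2)}$ for one of at most $K^2$ pairs $\{i,j\}$. This proves $(*)$.

By $(*)$, the inequality $\kappa(\xi R)<|R|/K$ already implies $\xi\in G$. Since $K^{17}<|R|/K$, the set $G$ is closed under addition and under multiplication by elements of $R$.

For $\xi\in G$, at least $|R|^2/K^8-|R|\ge|R|^2/(2K^8)$ ordered pairs $r\ne r'$ satisfy $(r-r')\xi\in P^{(2)}$. Hence $|G|\le2K^9|P|$.

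For each $t\in R$, the pigeonhole principle gives at least $|P|/K$ elements $x\in P^{(2)}$ with $tx\in P^{(2)}$. By $(*)$, an element $x\notin G$ occurs for at most $K^2$ values of $t$. Therefore
$$|R||P|/K\le|R|\,|G\cap P^{(2)}|+K^3|P|,$$
so $|G\cap P^{(2)}|\ge|P|/(2K)$. It follows that $P$ meets at most $|P^{(3)}|/|G\cap P^{(2)}|\le2K^3$ cosets of $G$. Together with $|G|\le2K^9|P|$, this bounds $\rho(U_P,U_G)$. ∎

### 3.2. The field and the functional

Assume the hypotheses of Theorem 3. We may enlarge $R$ so that $R=-R$, and take $M$ to be an integer. Put $\ell=\log N$ and $L=M\ell$.

Among the subfields of size at least $\sqrt N$, choose $F$ to maximise
$$\frac{|R\cap F|}{N}+\frac{\ell}{4\log|F|}.$$
Put $\Lambda=\log|F|$, so $\Lambda\ge\ell/2$. Comparison with $\mathbb F_q$ gives $|R\cap F|\ge N/2$. Let $\tau$ be uniform on $R\cap F$. A proper subfield $F'$ of $F$ has $\log|F'|\le\Lambda/2$, so comparison with $F'$ gives
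$$\Pr(\tau\notin F')\ge\frac{\ell}{8\log|F'|}\qquad\text{if }F'\subsetneq F\text{ and }|F'|\ge\sqrt N. \tag{4}$$

A *labelled variable* is a random vector $Y$ in a finite $F$-space, together with an auxiliary random variable called its label. We use these conventions.

- $\mathbf H(Y)$ is the entropy of $Y$ conditional on its label.
- Independent copies have independent labels, and a sum carries the labels of all its summands.
- $(Y\mid W)$ is $Y$ with $W$, and any label of $W$, added to its label.
- $Y^{*j}$ is the sum of $j$ independent copies of $Y$.

The distance $\rho$ extends to labelled variables by averaging over independent labels, and the inequalities in the first paragraph of (T3) persist. Using independent copies, define
$$\iota(Y;Z)=\mathbf H(Y+Z)-\mathbf H(Z),\qquad \Phi(Y)=\mathbb E_\tau\,\iota(\tau Y;Y)=\mathbb E_\tau\,\rho(Y,\tau Y).$$
Inside these expectations $\tau$ is a fixed scalar.

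The quantity $\iota(Y;Z)$ is the mutual information between $Y$ and $Y+Z$, given the labels. By data processing, it does not increase if we add an independent summand to $Z$, or apply a linear map to both variables.

For $t\neq0$ this gives $\mathbf H(Y^{*2})\le\mathbf H(Y^{*2}+tY)\le\mathbf H(Y)+2\iota(tY;Y)$. So $\iota(Y;Y)\le2\Phi(Y)$. The increments of $j\mapsto\mathbf H(Y^{*j})$ are non-increasing, and therefore
$$\mathbf H(Y^{*j})\le\mathbf H(Y)+2j\Phi(Y),\qquad \iota(Y;Y^{*2j})\le\tfrac2j\Phi(Y^{*j}). \tag{5}$$
For an $F$-linear map $\pi$, the fibring inequality gives
$$\Phi(Y)\ge\Phi(\pi Y)+\Phi(Y\mid\pi Y). \tag{6}$$

**Lemma 5.** *Every $F$-valued labelled variable $W$ satisfies*
$$\min\{\ell,\ \mathbf H(W),\ \Lambda-\mathbf H(W)\}=O(\Phi(W)+1).$$

*Proof.* Put $\phi=\Phi(W)+1$. We may assume that $\phi/\ell$ is smaller than a suitable absolute constant.

The triangle inequality gives $\rho(W,W)\le2\phi$. So fixing a suitable value of the label gives an unlabelled variable $W_0$ with $\rho(W_0,W)\le2\phi$ and $\rho(W_0,W_0)\le4\phi$. By (3), there is an $\exp(O(\phi))$-approximate group $P$ with $\rho(U_P,W)=O(\phi)$.

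By Markov's inequality, at least $N/4$ scalars $t\in R\cap F$ satisfy $\rho(U_P,tU_P)=O(\phi)$. For such $t$, the most likely value $z$ of $U_P-tU_P'$ satisfies $|P\cap(z+tP)|\ge\exp(-O(\phi))|P|$. By (2) and (T1), $\exp(O(\phi))$ translates of $P$ cover $tP$.

Lemma 4 now gives a subgroup $G$ with $\rho(W,U_G)=O(\phi)$, and hence $\Phi(U_G)=O(\phi)$. The subfield $F'=\{t\in F:tG\subseteq G\}$ has at least $N/4\ge\sqrt N$ elements. For $t\in F\setminus F'$, the $F'$-space $G+tG$ strictly contains $G$, so $\rho(U_G,tU_G)\ge\log|F'|$.

If $F'\ne F$, then (4) gives $\Phi(U_G)\ge\ell/8$, a contradiction. Thus $G=0$ or $G=F$, and $\mathbf H(W)$ is within $O(\phi)$ of $0$ or $\Lambda$. ∎

### 3.3. Construction of the subspace

Put
$$k=\lceil100\Lambda/\ell\rceil,\qquad s=800Mk.$$
Then $kL/s=\ell/800$ and $sL=O(M^2\Lambda)$.

**Step 1: a minimiser.** Among all labellings of $U_A$, choose $X$ to minimise
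$$\Psi=\Phi-\frac{\mathbf H}{13s}.$$
A minimiser exists because labellings correspond to probability measures on a simplex with a prescribed barycentre. These form a compact set on which $\Psi$ is continuous. The trivial labelling has $\Phi\le L$, so
$$\Phi(X)\le L,\qquad \log|A|-13sL\le\mathbf H(X)\le\log|A|. \tag{7}$$

Let $Y$ be independent of $X$, and let $t\in F^*$. Apply (6) to the pair $(Y,X)$ and the map $(y,x)\mapsto y+tx$. With the chain rule for $\mathbf H$, this gives
$$\Psi(Y)+\Psi(X)\ge\Psi(Y+tX)+\Psi(X\mid Y+tX).$$
The last term is at least $\Psi(X)$. Hence $\Psi(Y+tX)\le\Psi(Y)$.

Call a sum $\sum_j u_jX_j$ of independent copies of $X$, with fixed coefficients $u_j\in F^*$, a *combination*. By induction, every combination $Y$ has $\Psi(Y)\le\Psi(X)$. In particular,
$$\Phi(Y)\le2L\quad\text{for every combination }Y\text{ with }\mathbf H(Y)\le\mathbf H(X)+13sL. \tag{8}$$

**Step 2: three combinations.** Let $\tilde X=X^{*2s}$. By (5) and (8),
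$$\mathbf H(\tilde X)\le\mathbf H(X)+4sL,\qquad\Phi(\tilde X)\le2L,\qquad\iota(X;\tilde X)\le4L/s. \tag{9}$$

Consider the combinations $Z$ that have $\tilde X$ as a summand. For these put $g(Z)=\mathbb E_\tau\,\iota(\tau X;Z)$, so that $0\le g(Z)\le L$. Choose $Z$ so that $g(Z)+\mathbf H(Z)/s$ is within $\ell/400$ of its infimum, and is no larger than its value at $\tilde X$. Then $\mathbf H(Z)\le\mathbf H(X)+5sL$.

Let $\tilde Z=Z^{*2s}$. Again by (5) and (8),
$$\mathbf H(\tilde Z)\le\mathbf H(X)+13sL,\qquad\Phi(\tilde Z)\le2L,\qquad\iota(Z;\tilde Z)\le\ell/200. \tag{10}$$

Let $t_1,\dots,t_k$ be independent copies of $\tau$. For fixed values of these scalars, put
$$Z^+=Z-\sum_{i=2}^kt_i\tilde X_i,$$
where the $\tilde X_i$ are new independent copies of $\tilde X$. On average, $\mathbf H(Z^+)-\mathbf H(Z)\le k\Phi(\tilde X)\le2kL$. The choice of $Z$ therefore gives
$$g(Z)-\mathbb E\,g(Z^+)\le2kL/s+\ell/400=\ell/200. \tag{11}$$

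**Step 3: a coupling along lines.** Take $X$, a further copy $X^\circ$, the variable $Z$, the $\tilde X_i$ and the $t_i$ to be independent. Put
$$w=t_1+\dots+t_k,\qquad\Xi=X^\circ-wX,\qquad Y=Z+t_1X,\qquad Y^+=Z^++t_1X.$$

For the next two estimates, condition throughout on all labels and all $t_i$. We have
$$Y^++\Xi=(Z+X^\circ)-\sum_{i=2}^kt_i(X+\tilde X_i).$$
The $k$ bracketed variables are independent given $(X,X^\circ)$, and $\Xi$ is a function of $(X,X^\circ)$. So by (9),
$$I(X:Y^+\mid\Xi)\le\iota(X;Z)+(k-1)\,\iota(X;\tilde X)\le\ell/200.$$
Also $\Xi\to X\to Y\to Y^+$ is a Markov chain, so
$$\begin{aligned}I(X:Y\mid\Xi)-I(X:Y^+\mid\Xi)&=I(X:Y\mid Y^+,\Xi)\\&\le I(X:Y\mid Y^+)=\iota(t_1X;Z)-\iota(t_1X;Z^+).\end{aligned}$$
By (11), the last expression has average at most $\ell/200$.

From now on, all conditioning in $H$ and $I$ is displayed. Write $t=t_1$. Let $\Sigma$ consist of $w$, $\Xi$ and the labels of $X,X^\circ,Z$. The joint law of $(X,Y,\Xi)$ depends on the scalars only through $(t,w)$. So the two estimates give
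$$I(X:Y\mid\Sigma,t)\le\ell/100. \tag{12}$$

Given $\Sigma$, the variables $t,X,Z$ are independent. Since $\sum_iI(t_i:w)\le H(w)\le\Lambda$, for large $N_0$ we have
$$H(t\mid\Sigma)=H(t\mid w)\ge\log(N/2)-\Lambda/k\ge0.98\,\ell. \tag{13}$$

We also need to bound $I(X:\Sigma)$. For fixed scalars and new independent copies $X_1,\dots,X_k$ of $X$,
$$\mathbf H(\Xi)\le\mathbf H\Big(\sum_i(X_i-t_iX)\Big)\le\mathbf H(X^{*k})+\sum_i\iota(-t_iX;X).$$
The right side has average at most $\mathbf H(X)+3kL$. With (7), this gives
$$I(X:\Sigma)\le13sL+3kL=O(M^2\Lambda). \tag{14}$$

Now let $(X',Z')$ be a conditionally independent copy of $(X,Z)$ given $(\Sigma,t,Y)$. Put $v=X-X'$. Then
$$Z'=Z+tv.$$
By conditional independence and (12),
$$I(X':t,X,Z\mid\Sigma)=I(X':t,Y\mid\Sigma)=I(X:Y\mid\Sigma,t)\le\ell/100.$$
Combining this with (13) and (14), we obtain
$$H(t\mid\Sigma,X,X',Z)\ge0.97\,\ell,\qquad I(X:X')=O(M^2\Lambda). \tag{15}$$

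**Step 4: a flag.** Let $T$ be an $F$-subspace with $\Pr(v\in T)\le1/2$. Let $\pi$ and $\pi_v$ be the quotient maps by $T$ and by $T+Fv$. Take $\tilde Z$ independent of all variables in Step 3, and call its label $\Theta$.

The pairs $(Z',\Sigma)$ and $(Z,\Sigma)$ have the same law. So (10) and the chain rule give
$$\begin{aligned}\mathbf H(\pi\tilde Z)+\ell/200&\ge H\big(\pi(Z'+\tilde Z)\mid\Sigma,v,\Theta\big)\\&=H\big(\pi_v(Z'+\tilde Z)\mid\Sigma,v,\Theta\big)+H\big(\pi(Z'+\tilde Z)\mid\pi_v(Z'+\tilde Z),\Sigma,v,\Theta\big).\end{aligned}$$
The first term is at least $\mathbb E_v\mathbf H(\pi_v\tilde Z)$, by conditioning on $Z'$. In the second term, condition further on $X,X',Z,\tilde Z$. These variables determine $\pi_v(Z'+\tilde Z)=\pi_v(Z+\tilde Z)$. By (15), the second term is therefore at least
$$H(t\,\pi v\mid\Sigma,X,X',Z)\ge0.97\,\ell-\Pr(v\in T)\,\ell\ge0.47\,\ell.$$
Hence some value of $v$, necessarily outside $T$, satisfies $\mathbf H(\pi\tilde Z)-\mathbf H(\pi_v\tilde Z)\ge0.4\,\ell$.

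Starting from $T_0=0$, adjoin such vectors one at a time until we reach a subspace $T=T_m$ with $\Pr(v\in T)>1/2$. Let $\pi_j$ be the quotient map by $T_j$, and put $W_j=(\pi_{j-1}\tilde Z\mid\pi_j\tilde Z)$. After a translation depending on its label, $W_j$ takes values in $T_j/T_{j-1}\cong F$.

By construction, $\mathbf H(W_j)\ge0.4\,\ell$. By (6) and (10), $\sum_j\Phi(W_j)\le2L$. Lemma 5 shows that either $\Lambda-\mathbf H(W_j)=O(\Phi(W_j)+1)$ or, since $N_0$ is large, $\ell=O(\Phi(W_j))$. In both cases
$$\Lambda-\mathbf H(W_j)=O\big(1+\Phi(W_j)\Lambda/\ell\big).$$
Summing over $j$ and using (10) gives
$$\log|T|=m\Lambda\le\mathbf H(\tilde Z)+O(m+M\Lambda)\le\log|A|+O(m+M^2\Lambda).$$
This is the required bound on $|T|$.

Finally, let $u$ be the probability that two independent uniform elements of $A$ are congruent modulo $T$. The variables $X$ and $X'$ are each uniform on $A$, and they are congruent with probability greater than $1/2$. Data processing gives $I(X:X')\ge\frac12\log(1/u)-\log2$. By (15), $u\ge|F|^{-O(M^2)}$. Some coset of $T$ contains at least $u|A|$ elements of $A$, which proves Theorem 3. ∎

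## 4. From partial ovoids to approximate groups

In Sections 4 and 5, $p$ is odd and $\mathcal P$ is $\mathcal Q^+(2d-1,q)$, $\mathcal H(2d-1,q)$ or $\mathcal W(2d-1,q)$. Let $B$ be the associated form on $V=\mathbb F_q^{2d}$, linear in the first variable.

The values $B(x,x)$ lie in an additive group $\mathbb F_0$, equal to $\mathbb F_q$, $\mathbb F_{\sqrt q}$ or $\{0\}$ respectively. Put $q_0=|\mathbb F_0|$ and $\Omega=q^d$. Then $|V|=\Omega^2$ and $\theta=\Omega/q_0$.

Let $\psi$ be the canonical additive character of $\mathbb F_q$. The characters of $\mathbb F_0$ are the maps $z\mapsto\psi(tz/2)$ with $t\in\mathbb F_0$, and
$$\psi\big(t(B(x,y)+B(y,x))/2\big)=\psi(tB(x,y))\qquad(t\in\mathbb F_0). \tag{16}$$

A *lift* is a non-empty set $S$ of vectors representing the points of a partial ovoid, with one vector for each point. Thus, for $x,y\in S$, we have $B(x,y)=0$ if and only if $x=y$. Rescaling the vectors individually gives another lift.

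Let $\mu_S$ be the law of $x-x'$ for independent uniform $x,x'\in S$. Define
$$\beta_S(t)=\frac1{|S|}\Big\|\big(\psi(tB(x,y))\big)_{x,y\in S}\Big\|_{\rm op}\in[0,1],\qquad\Gamma(S)=\sum_{t\in\mathbb F_q}\beta_S(t)^{1/2}\le q.$$
Dilating $S$ does not change $\Gamma(S)$, and
$$\Gamma(S_1)\le(|S|/|S_1|)^{1/2}\,\Gamma(S)\qquad\text{for }S_1\subseteq S. \tag{17}$$

For a measure $\nu$ on $V$, put $\hat\nu(y)=\sum_x\nu(x)\psi(B(x,y))$. Let $t\nu$ be the image of $\nu$ under dilation by $t$. If $\mathcal M$ is the matrix $(\psi(tB(x,y)))$ indexed by $S_1\times S_2$, then
$$\mathbb E_{y\sim\mu_{S_2}}\widehat{t\mu_{S_1}}(y)=\frac{\operatorname{tr}\big((\mathcal M\mathcal M^*)^2\big)}{|S_1|^2|S_2|^2}\ge\frac{\|\mathcal M\|_{\rm op}^4}{|S_1|^2|S_2|^2}. \tag{18}$$

**Lemma 6.** *Let $S$ be a lift.*

1. $\|\mu_S\|^2\le\Gamma(S)/(q_0|S|)$.
2. *If $S_1,S_2\subseteq S$ have size at least $|S|/\lambda\ge2q$, then some $t\ne0$ satisfies*
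$$\mathbb E_{y\sim\mu_{S_2}}\widehat{t\mu_{S_1}}(y)\ge\big(4\lambda\Gamma(S)^2\big)^{-4}.$$

*Proof.* (1) Let $u=x-y+z$, with $x,y,z$ independent and uniform in $S$. Then $|S|\,\|\mu_S\|^2=\Pr(u\in S)\le\Pr(B(u,u)=0)$. By (16), the last probability equals
$$\frac1{q_0}\sum_{t\in\mathbb F_0}\mathbb E\,\psi\big(t(B(x,y)+B(y,z)-B(x,z))\big).$$
For fixed $z$, the expectation over $x,y$ has modulus at most $\beta_S(t)\le\beta_S(t)^{1/2}$.

(2) Let $b(t)$ be the mean of $\psi(tB(x,y))$ over $S_1\times S_2$. Then $b(0)=1$, while
$$\sum_tb(t)=\frac{q\,|S_1\cap S_2|}{|S_1||S_2|}\le\frac12.$$
So $\sum_{t\ne0}|b(t)|\ge1/2$. Also $|b(t)|\le\lambda\beta_S(t)$, so $\sum_t|b(t)|^{1/2}\le\lambda^{1/2}\Gamma(S)$. Hence $|b(t)|\ge1/(4\lambda\Gamma(S)^2)$ for some $t\ne0$. Now apply (18). ∎

**Lemma 7.** *Let $\mu,\nu_1,\nu_2$ be probability measures on $V$, with $\mu$ supported on $D$. Suppose $|\mathbb E_{y\sim\mu}\hat\nu_i(y)|\ge\gamma$ for $i=1,2$. Then*
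$$\|\nu_1*\nu_1\|^2\ge\frac{\gamma^4}{\Omega^2\|\mu\|^2},\qquad\|\nu_1*\nu_2\|^2\ge\frac{\gamma^4}{\Omega^2\|\mu\|^4|D-D|}.$$

*Proof.* Cauchy–Schwarz and Parseval give $\gamma^4\le\|\mu\|^2\sum_y|\hat\nu_1(y)|^4=\|\mu\|^2\Omega^2\|\nu_1*\nu_1\|^2$.

Also $\sum_{y\in D}|\hat\nu_i(y)|^2\ge\gamma^2/\|\mu\|^2$. Therefore
$$\frac{\gamma^4}{\|\mu\|^4}\le\sum_{z\in D-D}\ \sum_{y\in V}|\hat\nu_1(y)|^2|\hat\nu_2(y+z)|^2.$$
Each inner sum equals $\Omega^2\|\nu_1*(\chi\nu_2)\|^2$ for a character $\chi$, and so is at most $\Omega^2\|\nu_1*\nu_2\|^2$. ∎

For independent $u_i,u_i'$ with law $\nu_i$, we will also use
$$\|\nu_1*\nu_2\|^2=\Pr(u_1-u_1'=u_2-u_2'),\qquad\Pr(u_i-u_i'=z)\le\|\nu_i\|^2. \tag{19}$$

**Proposition 8.** *There is an absolute constant $D_1$ with the following property. Let $d\ge D_1$ and $2\le K\le q^{d/D_1}$. Let $S$ be a lift with $\Gamma(S)\le K$ and $|S|\ge\theta/K$. Then there are a lift $S'$ and a set $A$ such that:*

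1. *$|S'|\ge(1-1/K)|S|$, and $S'$ is a disjoint union of at most $K^{O(1)}$ dilates of subsets of $S$;*
2. *$A$ is a $K^{O(1)}$-approximate group, $|A|\le K^{O(1)}\Omega$, and a translate of $A$ contains $S'$;*
3. *if $t,t'\ne0$ and $\beta_{S'}(t),\beta_{S'}(t')\ge1/\lambda$, then $|tA+t'A|\le(K\lambda)^{O(1)}|A|$.*

*Proof.* Write $x\lesssim y$ for $x\le K^{O(1)}y$. For large $D_1$, the condition $|S|/\lambda\ge2q$ holds in each use of Lemma 6(2) below.

By Lemma 6(1), $\|\mu_S\|^2\lesssim1/\Omega$. Lemma 6(2) with $S_1=S_2=S$, and the first bound of Lemma 7, give
$$\|\mu_S\|^2\ge\|\mu_S*\mu_S\|^2\gtrsim1/\Omega.$$
By (T2), there is a $K^{O(1)}$-approximate group $P$ with $|P|\lesssim\Omega$, some translate of which contains a subset $S_0\subseteq S$ with $|S_0|\gtrsim|S|$. The measure $\mu_0=\mu_{S_0}$ is supported on $P^{(2)}$, and $\|\mu_0\|^2\lesssim1/\Omega$. By Lemma 6(2), we can fix $t_0\ne0$ with $\mathbb E_{\mu_0}\widehat{t_0\mu_0}\gtrsim1$.

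Let $S_1\subseteq S$ be any subset of size at least $|S|/K$. Lemma 6(2) gives $t_1\ne0$ with $\mathbb E_{\mu_0}\widehat{t_1\mu_{S_1}}\gtrsim1$. The second bound of Lemma 7 then gives $\|t_1\mu_{S_1}*t_0\mu_0\|^2\gtrsim1/\Omega$. By (19), independent uniform $x_1,\dots,x_4\in S_1$ satisfy
$$\Pr\big(t_1(x_1-x_2-x_3+x_4)\in t_0P^{(4)}\big)\gtrsim1.$$
Fixing $x_2,x_3,x_4$, we find $\gtrsim|S|$ elements of $S_1$ whose multiples by $t_1/t_0$ lie in one translate of $P^{(4)}$.

Remove such pieces from $S$ until fewer than $|S|/K$ elements remain. Let $S'$ be the union of the rescaled pieces. This proves (1).

We have $\|\mu_{S'}\|^2=\Omega^{-2}|S'|^{-4}\sum_y|\widehat{1_{S'}}(y)|^4$. The triangle inequality in $\ell^4$, applied to the pieces, gives $\|\mu_{S'}\|^2\lesssim1/\Omega$. So $D=S'-S'$ has $|D|\gtrsim\Omega$. Since $K^{O(1)}$ translates of $P$ cover $S'$, we also have $|D^{(5)}|\lesssim\Omega$. By (T1), the set $A=D-D$ satisfies (2).

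For (3), inequality (18) and Lemma 7 give $\|t\mu_{S'}*t'\mu_{S'}\|^2\ge(K\lambda)^{-O(1)}/\Omega$. By (19), the left side is at most $\|\mu_{S'}\|^4|tA\cap t'A|$. So $|tA\cap t'A|\ge(K\lambda)^{-O(1)}\Omega$, and inequality (2) finishes the proof. ∎

## 5. Partial ovoids in small subspaces

Let $C_0$ be the constant of Theorem 3.

**Proposition 9.** *There is an absolute constant $D_2$ with the following property. Let $b\ge1$, $p\ge D_2$ and $d\ge D_2b$. Let $F\subseteq\mathbb F_q$ be a subfield over which $B$ is bilinear. Let $T$ be an $F$-subspace of $V$ with*
$$|T|\le|F|^b\,C_0^{\,n}\,\Omega,\qquad\text{where } n=\dim_{\mathbb F_p}T.$$
*Then no lift $S\subseteq T$ satisfies both $|S|\ge|F|^{-b}\theta$ and $\Gamma(S)\le|F|^b$.*

*Proof.* Suppose that $S$ is such a lift, and put $f=|F|$.

**Case 1: $[\mathbb F_q:F]>\log p$.** In this case $f\le3^h$.

Regard $T$ as $\mathbb F_p^n$. In a basis of $\mathbb F_0$, the equation $B(x,x)=0$ becomes a system of at most $h$ quadratic equations. Its differential at $x$ is the map $T\to\mathbb F_0$ given by $u\mapsto B(u,x)+B(x,u)$.

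By (16), the index of the image of this map is the number of $t\in\mathbb F_0$ such that $\psi(tB(u,x))=1$ for all $u\in T$. For fixed $t$, the proportion of $x\in S$ with this property is at most
$$\mathbb E_{x\in S}\big|\mathbb E_{u\in S}\psi(tB(u,x))\big|\le\beta_S(t).$$
So the average index is at most $\Gamma(S)\le f^b$. For at least half of the $x\in S$, the image therefore has size at least $q_0/(2f^b)$.

For each such $x$, choose a maximal subset of the equations whose differentials at $x$ are independent. One subset, say of size $j$, is chosen for all $x$ in a set $S_1$ with $|S_1|\ge2^{-h-1}|S|$. Here $p^j\ge q_0/(2f^b)$. By the Jacobian criterion, $S_1$ lies in the union of the components of dimension $m=n-j$ of the zero set of these $j$ equations. This union has degree at most $2^h$.

For $y\in S_1$, the indicator of $B(x,y)=0$ on $T$ is a polynomial in $x$ of degree at most $h(p-1)$. These polynomials restrict to the delta functions on $S_1$, so they are linearly independent there. By (T4),
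$$|S|\le2^{2h+1}\binom{hp+m}{m}.$$

Since $p^n\ge|S|\ge q^{d-1-b}$, we have $m\ge(d-2-b)h\ge dh/2\ge bh$, and also $n\le2m$. Consequently
$$\binom{hp+m}m\le p^m\Big(\frac6d+\frac3p\Big)^m,\qquad p^m=\frac{|T|}{p^j}\le2f^{3b}C_0^{\,n}|S|\le2\,(27C_0^2)^m|S|.$$
Together these give $1\le\big(432\,C_0^2\,(6/d+3/p)\big)^m$, which is false for large $D_2$.

**Case 2: $[\mathbb F_q:F]\le\log p$.** For $t\in\mathbb F_q$, define the $F$-bilinear form $B_t=\operatorname{Tr}_{\mathbb F_q/F}(tB)$. For an affine $F$-subspace $E\subseteq T$, put
$$Z(E)=\{t:B_t=0\text{ on }E\times E\},\qquad J(E)=|S\cap E|\;|E|^{-9/10}\,|Z(E)|^{10}.$$
Choose $E$ to maximise $J$, and write $Z=Z(E)$. This is an $F$-subspace of $\mathbb F_q$.

If $p\ge C_0^{100}$, then $|T|^{0.99}\le q^{d+b}$. Hence, for large $D_2$,
$$|S\cap E|\ge q^{-10}J(T)\ge q^{d/11-2b-11}>2q. \tag{20}$$

Let $x,y$ be independent and uniform in $S\cap E$. Fix $t\notin Z$. Let $r\ge1$ be the rank of $B_t$ on the linear span of $E$, and let $K_1,K_2$ be its left and right kernels on that span.

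*The character sum.* A coset of $K_i$ that meets $E$ does so in codimension at least $r-1$. By maximality of $J$, it contains at most a proportion $f^{-0.9(r-1)}$ of $S\cap E$. The character matrix of a perfect pairing of $r$-dimensional $F$-spaces has norm $f^{r/2}$. Therefore
$$|\mathbb E\,\psi(tB(x,y))|\le f^{r/2-0.9(r-1)}=f^{0.9-0.4r}. \tag{21}$$

*The tangent space.* Put
$$Z_t=\{u\in\mathbb F_q:B_u(K_1,K_2)=0\},\qquad j=\dim_F(Z_t/Z).$$
Since $t\in Z_t$, we have $j\ge1$. We claim that $49j\le r$.

Fixing the cosets of $K_1$ and $K_2$ cuts $E$ into parallel affine subspaces of codimension at most $2r$. Let $E_1$ be one in which $S$ is densest, and pick $a\in E_1$. For $u\in Z_t$ and $z,z'\in E_1$,
$$B_u(z,z')=B_u(z,a)+B_u(a,z')-B_u(a,a).$$
Next fix the values of the $2j$ linear forms $B_u(\cdot,a)$ and $B_u(a,\cdot)$, with $u$ running over a basis of $Z_t$ modulo $Z$. Again choose a densest part, and call it $E_2$.

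Every $B_u$ with $u\in Z_t$ is constant on $E_2\times E_2$. The constant is zero, because $E_2$ contains a vector $z\in S$ and $B(z,z)=0$. Thus
$$J(E_2)\ge f^{-(2r+2j)/10+10j}J(E).$$
Maximality gives $49j\le r$. In particular $r\ge49$.

*Counting forms of rank $r$.* In the affine $F$-space $\mathbb F_q/Z$, the forms of rank at most $r$ are cut out by minors of degree $r+1$. At a form $t$ of rank exactly $r$, the tangent space defined by these minors is $Z_t/Z$. To see this, choose bases in which $B_t$ has matrix $\operatorname{diag}(I_r,0)$.

So every form of rank $r$ lies on a component of dimension at most $r/49$. By (T4), the number of such forms is at most
$$(r+1)^{[\mathbb F_q:F]}f^{r/49}\le f^{\log(r+1)+r/49}.$$
For $r\ge49$ we have $\log(r+1)+r/49+0.9-0.4r\le-r/4$. So (21) gives
$$\Pr(B(x,y)=0)=\frac{|Z|}q\sum_{t\in\mathbb F_q/Z}\mathbb E\,\psi(tB(x,y))\ge\frac1q\Big(1-\sum_{r\ge49}f^{-r/4}\Big)\ge\frac1{2q}.$$
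Since $S$ is a lift, the left side equals $1/|S\cap E|$. This contradicts (20). ∎

## 6. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* The embeddings
$$\mathcal Q(2d,q)\subset\mathcal Q^+(2d+1,q),\quad\mathcal Q^-(2d+1,q)\subset\mathcal Q^+(2d+3,q),\quad\mathcal H(2d,q)\subset\mathcal H(2d+1,q)$$
preserve partial ovoids and the value of $\theta$, and they increase the rank. So it suffices to treat the three families of Section 4. Since $|\mathcal O|\le2\theta$, we may assume that $d$ is large.

Fix an absolute constant $p_0>\max(N_0+1,D_2)$. If $p<p_0$, then (1) gives
$$|\mathcal O|/\theta\le2\big((2d)^{p_0}2^{1-d}\big)^h,$$
which is enough. So let $p\ge p_0$.

Suppose that $|\mathcal O|\ge\alpha\theta$ with $0<\alpha\le1$, and put $\omega=1+\log(1/\alpha)$. We must show that $d=O(\omega^2)$. Put
$$K_0=\max(N_0,9)^4/\alpha^2,$$
so that $\log K_0=O(\omega)$. We may assume that $\max(q,K_0)\le q^{d/D_1}$, since otherwise $d=O(\omega)$.

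**The iteration.** We construct pairs $(S,K)$, where $S$ is a lift and
$$\Gamma(S)\le K,\qquad K\ge K_0^{1/2},\qquad|S|\ge\alpha\theta/2\ge\theta/K.$$
Start with any lift of $\mathcal O$ and with $K=\max(q,K_0)$. Given $(S,K)$, let $S'$ and $A$ be as in Proposition 8. For $\lambda\ge1$ put
$$R_\lambda=\{t\ne0:\beta_{S'}(t)\ge1/\lambda\}.$$
There are three cases.

*(a) $K>K_0$, and $|R_\lambda|\le(K\lambda)^{1/4}$ for all $\lambda\ge1$.* A dyadic decomposition gives
$$\Gamma(S')\le1+\sum_{j\ge0}2^{-j/2}(2^{j+1}K)^{1/4}\le1+8K^{1/4}\le K^{1/2}.$$
Continue with the pair $(S',K^{1/2})$. The total proportion of points lost in all such steps is at most $\sum1/K\le2/K_0<1/2$.

*(b) $K>K_0$, and $N=|R_\lambda|>(K\lambda)^{1/4}$ for some $\lambda\geq 1$.* Stop. Pick $t'\in R_\lambda$ and put $R=R_\lambda/t'$. Then $N\ge N_0$ and $K\le N^4$. By Proposition 8(3), $|A+tA|\le N^{O(1)}|A|$ for all $t\in R$.

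*(c) $K\le K_0$.* Stop, and put $R=\mathbb F_p^*$ and $N=p-1$. Since $A$ is a $K^{O(1)}$-approximate group, replacing $t$ by $2t$ or by $t+1$ multiplies the number of translates of $A$ needed to cover $tA$ by at most $K^{O(1)}$. Binary expansion gives
$$|A+tA|\le K^{O(\log p)}|A|\le N^{O(\omega)}|A|\qquad(t\in R).$$

**Conclusion.** The process ends in case (b) or (c). In both cases Theorem 3 applies to $A$ with $M=O(\omega)$, and $K\le N^{O(\omega)}$. Let $F$, $T$ and $a$ be as in that theorem. Then $K\le|F|^{O(\omega)}$.

The set $A$ meets at most
$$\frac{|A+A|}{|A\cap(a+T)|}\le|F|^{O(\omega^2)}$$
cosets of $T$, and the same holds for $S'$. By Proposition 8(1), one coset of $T$ contains a dilate $S''$ of a subset of $S$, with $|S''|\ge|F|^{-O(\omega^2)}|S|$. By (17), $\Gamma(S'')\le|F|^{O(\omega^2)}$.

Enlarge $T$ by at most one dimension so that it contains this coset. In the Hermitian case, replace $F$ by $F\cap\mathbb F_{\sqrt q}$, which has size at least $|F|^{1/2}$. Now $B$ is $F$-bilinear, $S''\subseteq T$, and for some $b=O(\omega^2)$ with $b\geq 1$,
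$$|T|\le|F|^b\,C_0^{\dim_{\mathbb F_p}T}\,\Omega,\qquad|S''|\ge|F|^{-b}\theta,\qquad\Gamma(S'')\le|F|^b.$$
Proposition 9 forces $d<D_2b=O(\omega^2)$. ∎

*Proof of Corollary 2.* (1) Consider more generally non-negative integer weights on the points, with total $m\ge1$ on each generator. If every non-zero weight equals $m$, the support is an ovoid. Otherwise, choose a point $P$ of weight $w$ with $0<w<m$. Give each line of the polar space through $P$ the total weight of its other points. This is a weighting of the same kind on $P^\perp/P$, with total $m-w$. After at most $m-1$ steps we obtain an ovoid. Hence $d-m+1<d_0$.

(2) In these polar spaces, the trivial sets are those built from point-pencils by complements and disjoint unions. Call a disjoint union of point-pencils *small*. A small set contains fewer than half of the generators, so the complements of two small sets always meet.

Suppose that the pencil at $P$ lies in the small set given by a partial ovoid $\mathcal O$. Then $P\in\mathcal O$, since otherwise $\mathcal O\cap P^\perp$ would project to an ovoid of $P^\perp/P$. So a disjoint union of a small set and the complement of a small set is again the complement of a small set.

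Thus every trivial set is small or has a small complement, and Theorem 1 gives the bound. ∎
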